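\documentclass[10pt]{article}
\usepackage[a4paper,height=220mm,width=150mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Cc}{C^\infty_{\mathrm{c}}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wick}[1]{{:}#1{:}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
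\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Euclidean invariance of all Gibbs measures\\ of the two-dimensional $P(\Phi)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Gibbs measure of the $P(\Phi)$ model in the plane is invariant under all translations, rotations and reflections, and is reflection positive. The coupling, the degree of the polynomial and the number of field components are arbitrary, and no temperedness is assumed. It follows that every extremal Gibbs measure satisfies all Osterwalder-Schrader axioms, including clustering. Translational invariance comes from a Mermin-Wagner argument based on a flow that preserves the free field. The remaining symmetries come from repeated reflections of a strip and an entropy estimate.
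\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the set of all Gibbs measures of the $P(\Phi)_2$ model, that is, of all solutions of its Dobrushin-Lanford-Ruelle (DLR) equations in the plane. We prove that each of them is a Euclidean quantum field theory. The difficulty lies in the symmetry. A finite volume approximation breaks a part of the Euclidean group. The usual ways to recover it are to prove uniqueness of the limit, to use correlation inequalities, or to choose the approximation with care, as in the construction on spheres by Duch, Dybalski and Jahandideh~\cite{DDJ}. We show that Euclidean invariance, and reflection positivity as well, follow from the DLR equations alone. In particular, at no value of the coupling does the model have a state with a localized interface, a crystalline phase or an anisotropic phase. For translations this is a continuum counterpart of the Aizenman-Higuchi theorem on the planar Ising model~\cite{Aizenman,Higuchi}.

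Let $d\in\bN_+$ and let $n\geq4$ be even. We call a polynomial $P:\bR^d\to\bR$ of degree $n$ \emph{admissible} if its homogeneous part $P_n$ of degree $n$ is strictly positive on $\bR^d\setminus\{0\}$. For $d=1$ this means that $P$ is bounded from below. Let $\nu$ be the centered Gaussian measure on $\sD'(\bR^2,\bR^d)$ with covariance $G:=(1-\Delta)^{-1}$. Under $\nu$ the variable $\phi(f)$ is defined for all $f\in\mfh:=H^{-1}(\bR^2,\bR^d)$. For bounded $g$ of compact support we put
\begin{equation*}
 V(g):=\int_{\bR^2} g(x)\,\wick{P(\phi(x))}\,\rd x,\qquad V(\Lambda):=V(1_\Lambda),
\end{equation*}
with Wick ordering relative to $\nu$. For an open set $O$ let $\cF(O)$ be the $\sigma$-algebra generated by $\phi(f)$, $f\in\Cc(O)$. A function is \emph{local} if it is $\cF(O)$-measurable for some bounded $O$. For a closed set $D$ let $\cF_D$ be the $\nu$-complete $\sigma$-algebra generated by $\phi(f)$ with $f\in\mfh$ supported in $D$. We write $\mu(F)$ for $\int F\,\rd\mu$.

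\begin{dfn}\label{dfn:gibbs}
For an open disc $\Lambda$ let $\cG_\Lambda=\cG_\Lambda(P)$ be the set of probability measures of the form $\psi\,\re^{-V(\Lambda)}\nu$, where $\psi\geq0$ is $\cF_{\Lambda^c}$-measurable. A probability measure $\mu$ on $\sD'(\bR^2,\bR^d)$ is a \emph{Gibbs measure} if for every disc $\Lambda$ and every bounded open $O$ it agrees on $\cF(O)$ with an element of $\cG_\Lambda$. The set of Gibbs measures is denoted by $\cG=\cG(P)$.
\end{dfn}

This is the notion introduced by Guerra, Rosen and Simon~\cite{GRS75}, see Lemma~\ref{lem:dlr}. It contains no assumption on moments or on the behavior at infinity. A measure $\mu$ is \emph{reflection positive} with respect to a line if $\mu(\overline{\Theta F}\,F)\geq0$ for all bounded local $F$ that depend on the field on one side of the line, where $\Theta$ is the reflection in that line. It has the \emph{cluster property} if $\mu(F\,F'_z)\to\mu(F)\mu(F')$ as $|z|\to\infty$ for all $F,F'\in L_2(\mu)$, where $F'_z$ is the translate of $F'$ by $z$. Our result is the following.

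\begin{thm}\label{thm:main}
Let $P$ be admissible. Every $\mu\in\cG(P)$ is invariant under all translations, rotations and reflections of the plane and is reflection positive with respect to every line. Moreover:
\begin{enumerate}
\item[(A)] Every $\mu\in\cG(P)$ is concentrated on $\sS'(\bR^2,\bR^d)$, and for all $f$ in the unit ball of a Schwartz semi-norm depending only on $P$ we have
\begin{equation}\label{eq:regularity}
 \mu\big(\exp(\phi(f)^2)\big)\leq2.
\end{equation}
\item[(B)] Let $P_k\to P$ be admissible polynomials of degree $n$, let $\Lambda_k$ be discs increasing to $\bR^2$, and let $\mu_k\in\cG_{\Lambda_k}(P_k)$. Then a subsequence of $(\mu_k)$ converges on all bounded local functions to an element of $\cG(P)$. In particular, $\cG(P)$ is not empty.
\item[(C)] A Gibbs measure is an extreme point of $\cG(P)$ if and only if it has the cluster property. Every Gibbs measure is a mixture of extreme points.
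\end{enumerate}
\end{thm}

\begin{rem}
The bound~\eqref{eq:regularity} implies the regularity axiom of~\cite{OS2}. Thus every extremal Gibbs measure satisfies all Osterwalder-Schrader axioms and defines a Wightman theory with a unique vacuum. The theorem says nothing about the number of such measures or about the rate at which correlations decay. Several phases can coexist~\cite{GJ,Imbrie}.
\end{rem}

\begin{rem}
Item~(B) applies to the measures proportional to $\re^{-V(g_k)}\nu$, where $g_k\geq0$ equals $1$ on $\Lambda_k$, for instance to radial cutoffs. It applies also to the measures on tori of side $\ell\to\infty$. Indeed, on the disc of radius $\ell/4$ the periodic free field is absolutely continuous with respect to $\nu$ and has the same conditional laws in smaller discs, and the change of Wick ordering alters the coefficients of $P$ by $o(1)$, cf.~\cite{GRS76}. So in two dimensions the limits of periodic measures are rotationally invariant and the limits with radial cutoffs are translationally invariant. These are the two properties that the introduction of~\cite{DDJ} singles out as unclear for constructions of the type of~\cite{GH,AK}.
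\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Translational invariance is Proposition~\ref{prop:translation}. Proposition~\ref{prop:reflection} gives reflection invariance and reflection positivity for the line $x_1=0$. The set $\cG$ is mapped to itself by every Euclidean transformation, so both properties hold for every line. Every rotation is a product of two reflections. Item~(A) follows from the case $m=1$ of Proposition~\ref{prop:moments} and Minlos' theorem, Item~(B) from Proposition~\ref{prop:tightness}, and Item~(C) is Proposition~\ref{prop:cluster}.
\end{proof}

The classical theory of the model is presented in~\cite{Simon,GJ}. For $d=1$ and every $P$, Fr\"ohlich and Simon~\cite{FS} constructed particular Gibbs measures satisfying all the axioms, and the decomposition of a Euclidean invariant theory into pure phases was studied in~\cite{Frohlich}. Streater~\cite{Streater} derived Lorentz invariance of the vacuum in the Hamiltonian construction from the spectrum condition. The construction in~\cite{DDJ} gives, for $d=1$ and every $P$, a Euclidean invariant and reflection positive measure without correlation inequalities. Results on the whole set of Gibbs measures are fewer. Albeverio, H{\o}egh-Krohn and Zegarli\'nski proved uniqueness within classes of regular Gibbs measures of scalar models, at weak coupling~\cite{AHZ1} and where the pressure is differentiable in the external field~\cite{AHZ2}. Uniqueness of the invariant measure of the $\Phi^4_2$ dynamics, and hence its Euclidean invariance, holds in the whole high temperature phase~\cite{BDW}; see also~\cite{DG} for weak coupling and~\cite{BDV} for DLR equations on the line. To our knowledge, in the presence of several phases it was not known that Gibbs measures must be translationally invariant, even for $\Phi^4_2$.

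Our proof adapts several known ideas. The a priori bound combines the Da Prato-Debussche decomposition~\cite{DPD} with the energy method and the tilting argument of Hairer and Steele~\cite{HS}, as in~\cite{DDJ}. That a superlinear drift gives bounds independent of the boundary data is familiar from~\cite{MoW}. The Mermin-Wagner argument was applied to spatial translations of particle systems in~\cite{Mermin,FP,Richthammer}. It does not transfer directly to fields, because a diffeomorphism that is not conformal makes the law of the field singular with respect to the original one. The new ingredient is a localized translation that preserves $\nu$ exactly. The treatment of reflections uses repeated reflections, as in chessboard estimates~\cite{FILS}, together with the Gibbs variational principle~\cite{Georgii}. Related entropy arguments for lattice systems appear in~\cite{GKS}. Here they produce a reflection positive Gibbs measure that agrees with the given one on a strip, and translational invariance then identifies the two.

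The paper is organized as follows. Sec.~\ref{sec:dlr} fixes the notation. In Sec.~\ref{sec:apriori} we prove a bound that is uniform in the boundary condition. It yields moment estimates in Sec.~\ref{sec:integrability} and compactness in Sec.~\ref{sec:tightness}. Translational invariance is proved in Sec.~\ref{sec:translation}. In Sec.~\ref{sec:entropy} we show that changing the boundary condition costs an entropy proportional to the perimeter. This is used in Sec.~\ref{sec:reflection} to prove reflection invariance and positivity. Sec.~\ref{sec:cluster} treats clustering. Appendix~\ref{sec:spaces} contains deterministic estimates, and Appendix~\ref{sec:stochastic} states the standard results on the free field that we use.

\section{DLR equations}\label{sec:dlr}

We denote by $B(x,r)$ the open disc of center $x$ and radius $r$, and put $B_r:=B(0,r)$. Constants $C$ may change from line to line. They are uniform for $P$ in compact sets of admissible polynomials of degree $n$. The norm of $\mfh$ and of its tensor powers is $\|\cdot\|$. For $u\in\mfh^{\otimes m}$ let $I_m(u)$ be the Wick polynomial with kernel $u$, so that $I_m(f_1\otimes\dots\otimes f_m)=\wick{\phi(f_1)\cdots\phi(f_m)}$. We say that $u$ is supported in $D\subset\bR^2$ if its support lies in $D^m$. We may assume that $P(\tau)=\sum_{m=1}^n\langle a_m,\tau^{\otimes m}\rangle$ with symmetric tensors $a_m$. Then
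\begin{equation*}
 V(g)=\sum_{m=1}^nI_m(k_m(g)),\qquad k_m(g):=\int g(x)\,a_m\,\delta_x^{\otimes m}\,\rd x.
\end{equation*}
The relative entropy is denoted by $\Ent(\cdot|\cdot)$.

\begin{dfn}
Fix $\chi\in\Cc(B_1)$ whose translates $\chi_y$, $y\in\bZ^2$, sum to $1$. For $u\in\mfh^{\otimes m}$, $\by\in(\bZ^2)^m$ and a bounded operator $\sT$ on $\mfh$ we put $u_\by:=(\chi_{y_1}\otimes\dots\otimes\chi_{y_m})u$ and
\begin{equation*}
 \|u\|_\Sigma:=\sum_\by\|u_\by\|,\qquad
 |\sT|_\Sigma:=\sup_{y\in\bZ^2}\sum_{w\in\bZ^2}\big(\|\chi_y\sT\chi_w\|+\|\chi_w\sT\chi_y\|\big).
\end{equation*}
We write $\sT_i$ for $\sT$ acting on the $i$-th tensor factor, and $\sT^{(m)}:=\sT_1+\dots+\sT_m$.
\end{dfn}

\begin{dfn}
For a disc $\Lambda$ let $e_\Lambda$ be the orthogonal projection of $\mfh$ onto the elements supported in $\Lambda^c$. For bounded $F$ let
\begin{equation*}
 \gamma_\Lambda F:=\nu\big(F\re^{-V(\Lambda)}\,\big|\,\cF_{\Lambda^c}\big)\big/\nu\big(\re^{-V(\Lambda)}\,\big|\,\cF_{\Lambda^c}\big).
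\end{equation*}
For $\sigma\ll\nu$ the measure $\sigma\gamma_\Lambda$ is defined by $F\mapsto\sigma(\gamma_\Lambda F)$.
\end{dfn}

A measure is \emph{locally absolutely continuous} if it is absolutely continuous with respect to $\nu$ on each $\cF(O)$ with $O$ bounded. Local functions defined $\nu$-almost everywhere, such as Wick polynomials with compactly supported kernels, are defined almost everywhere for any such measure.

\begin{lem}\label{lem:dlr}
Let $\Lambda$ be a disc.
\begin{enumerate}
\item[(A)] If $O\supset\bar\Lambda$ is open and $F$ is $\cF(O)$-measurable, then so is $\gamma_\Lambda F$.
\item[(B)] For every probability measure $\sigma\ll\nu$ we have $\sigma\gamma_\Lambda\in\cG_\Lambda$. If $\sigma\in\cG_\Lambda$, then $\sigma(F|\cF_{\Lambda^c})=\gamma_\Lambda F$. If $\Lambda\subset\Lambda'$, then $\cG_{\Lambda'}\subset\cG_\Lambda$.
\item[(C)] A probability measure $\mu$ belongs to $\cG$ if and only if it is locally absolutely continuous and $\mu(F)=\mu(\gamma_\Lambda F)$ for all discs $\Lambda$ and all bounded local $F$.
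\end{enumerate}
\end{lem}
\begin{proof}
We have $1-e_\Lambda=(1-\Delta)G_\Lambda$, where $G_\Lambda$ is the Dirichlet Green operator of $1-\Delta$ in $\Lambda$. The range of this operator is supported in $\bar\Lambda$, so $e_\Lambda$ preserves the closure of $\Cc(O)$ in $\mfh$. Since $\nu(\cdot|\cF_{\Lambda^c})$ is the second quantization of $e_\Lambda$, (A) follows. If $\sigma=\varrho\nu$, then $\sigma\gamma_\Lambda=\psi\re^{-V(\Lambda)}\nu$ with $\psi=\nu(\varrho|\cF_{\Lambda^c})/\nu(\re^{-V(\Lambda)}|\cF_{\Lambda^c})$. The rest of (B) is immediate. Item~(C) follows from (A) and (B), with $\varrho$ the density of $\mu$ on $\cF(O)$.
\end{proof}

\section{A priori bound}\label{sec:apriori}

In this section we compare an element of $\cG_\Lambda$ with the free field by running their stochastic quantization equations with the same noise. The resulting bound does not depend on the weight $\psi$ in Definition~\ref{dfn:gibbs}. This is why no temperedness is needed in Theorem~\ref{thm:main}.

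\begin{dfn}
A \emph{cylindrical function in} an open set $O$ is a function $F=\hat F(\phi(f_1),\dots,\phi(f_k))$, where $f_j\in\Cc(O)$ and $\hat F$ is real, smooth, bounded and has bounded gradient. Its derivative is $DF:=\sum_j(\partial_j\hat F)f_j\in\mfh$.
\end{dfn}

\begin{prop}\label{prop:apriori}
For every $m\in\bN_+$ there is $C$ with the following property. Let $\Lambda$ be a disc containing $B(y_i,4)$, $i=1,\dots,m$, and let $F$ be a cylindrical function in $\bigcup_iB(y_i,1)$ with $\|DF\|\leq L$ everywhere. Then for all $\mu\in\cG_\Lambda$
\begin{equation*}
 \log\mu(\re^F)\leq\nu(F)+CL(1+L).
\end{equation*}
\end{prop}
\begin{proof}
\emph{Step 1: reduction to finite dimension.} Let $\mu=\psi\re^{-V(\Lambda)}\nu$. The weight $\psi$ is a limit in $L_1(\re^{-V(\Lambda)}\nu)$ of functions $\re^U$, where $U$ is cylindrical in the complement of $\bigcup_i\overline{B(y_i,3)}$. As $F$ is bounded, we may assume that $\psi=\re^U$, provided that our constants do not depend on $U$. Let $\mu^F$ be the probability measure proportional to $\re^F\mu$. By Jensen's inequality $\log\mu(\re^F)\leq\mu^F(F)$.

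Let $\bT=[-\ell/2,\ell/2)^2$ be a torus large enough to contain $\Lambda$ and the supports of all test functions involved. Let $\Pi$ be the projection onto the Fourier modes $|k|\leq N$, and let $\nu_{\ell,N}$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$ on the range of $\Pi$. Until the end of the proof Wick ordering refers to $\nu_{\ell,N}$. Let $\sigma$ be the probability measure proportional to $\exp(F+U-\int_\Lambda\wick{P(\phi)})\,\nu_{\ell,N}$. By Lemma~\ref{lem:torus}~(A), $\sigma(F)\to\mu^F(F)$ and $\nu_{\ell,N}(F)\to\nu(F)$ as $N\to\infty$ and then $\ell\to\infty$. So it is enough to show, for fixed $\ell$ and large $N$, that
\begin{equation}\label{eq:goal}
 \sigma(F)-\nu_{\ell,N}(F)\leq CL(1+L).
\end{equation}
Put $Q(\phi):=DF(\phi)+DU(\phi)-1_\Lambda\wick{\nabla P(\phi)}$. The density of $\sigma$ is bounded in $L_2(\nu_{\ell,N})$ uniformly in $N$, and $DF+DU$ takes values in a fixed bounded subset of a finite-dimensional space. Hence, by Lemma~\ref{lem:torus}~(C), for large $N$
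\begin{equation}\label{eq:galerkin}
 \sigma\big(\|(1-\Pi)Q\|^2_{H^{-1}(\bT)}\big)\leq1.
\end{equation}

\emph{Step 2: coupling.} Let $w$ be a standard Brownian motion in the range of $\Pi$, which carries the $L_2$ norm. Consider
\begin{equation*}
 \rd X=-(1-\Delta)X\,\rd t+\sqrt2\,\rd w,\qquad
 \rd\varPhi=\big(-(1-\Delta)\varPhi+\Pi Q(\varPhi)\big)\,\rd t+\sqrt2\,\rd w.
\end{equation*}
These are non-explosive finite-dimensional gradient diffusions with invariant measures $\nu_{\ell,N}$ and $\sigma$. We start them from $\nu_{\ell,N}\otimes\sigma$, so that each is stationary, and put $\varPsi:=\varPhi-X$. Expanding the Wick polynomial we get
\begin{equation*}
 \varPsi\cdot\wick{\nabla P(\varPhi)}=nP_n(\varPsi)+\sum_{1\leq|\beta|\leq n-1}Z_\beta\,\varPsi^\beta,
\end{equation*}
where $\varPsi^\beta$ is a monomial and $Z_\beta$ is a Wick polynomial in $X$ with coefficients determined by $P$.

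\emph{Step 3: local energy estimate.} Fix $y=y_i$ and let $E(r):=\int_{B(y,r)}(|\nabla\varPsi|^2+|\varPsi|^n)$. For $2\leq r<r'\leq3$ choose $\eta\in\Cc(B(y,r'))$ with $0\leq\eta\leq1$, $\eta=1$ on $B(y,r)$ and $\|\eta\|_{C^2}\leq C(r'-r)^{-2}$. We test the equation for $\varPsi$ with $\eta\varPsi$. Since $\eta\,DU=0$,
\begin{multline*}
 \frac12\,\partial_t\int\eta|\varPsi|^2+\int\eta\big(|\nabla\varPsi|^2+|\varPsi|^2+nP_n(\varPsi)\big)\\
 =\frac12\int(\Delta\eta)|\varPsi|^2-\sum_\beta\langle\eta Z_\beta,\varPsi^\beta\rangle+\langle\eta\varPsi,DF\rangle-\langle\eta\varPsi,(1-\Pi)Q\rangle.
\end{multline*}
The second integral on the left is at least $cE(r)$, with $c>0$ depending on $P_n$. On the right we use $\int_{B(y,r')}|\varPsi|^2\leq CE(r')^{2/n}$ for the first term, Lemma~\ref{lem:product} for the second, and $\|\eta\varPsi\|_{H^1}\leq C\|\eta\|_{C^1}(1+E(r'))^{1/2}$ for the last two. By Young's inequality the right-hand side is at most
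\begin{equation*}
 \frac c2\,E(r')+C(r'-r)^{-K}\Big(1+L^2+\|(1-\Pi)Q\|_{H^{-1}(\bT)}^2+\sum_\beta\|\xi Z_\beta\|^p_{L^{-\kappa}_p}\Big).
\end{equation*}
Here $K,\kappa,p$ depend only on $n$, and $\xi\in\Cc(B(y,4))$ is a fixed function equal to $1$ on $B(y,3)$. Choose $T$ so large that $\bE\|\varPsi(0)\|^2_{L_2}\leq T$, and let $\bar E(r):=T^{-1}\int_0^T\bE E(r)\,\rd t$. This quantity is finite. By~\eqref{eq:galerkin} and Lemma~\ref{lem:torus}~(B),
\begin{equation*}
 \bar E(r)\leq\tfrac12\bar E(r')+C(1+L^2)(r'-r)^{-K}.
\end{equation*}
We iterate this along $r_j=3-\lambda^j$, $j\geq0$, where $\lambda^K=3/4$. Since $2^{-j}\bar E(3)\to0$, we obtain $\bar E(2)\leq C(1+L^2)$.

\emph{Step 4: conclusion.} Multiplying $\varPsi$ by a cutoff function equal to $1$ on $\bigcup_iB(y_i,1)$ we see that $|F(\varPhi)-F(X)|\leq CL\sum_i\|\varPsi\|_{H^1(B(y_i,2))}$. We take the expectation, average over $t\in[0,T]$ and apply Step~3 to each $y_i$. This gives~\eqref{eq:goal}.
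\end{proof}

\section{Integrability}\label{sec:integrability}

\begin{prop}\label{prop:moments}
For all $m\in\bN_+$ and $p\in[1,\infty)$ there is $C_{m,p}$ such that
\begin{equation*}
 \|I_m(u)\|_{L_p(\mu)}\leq C_{m,p}\,\|u\|_\Sigma
\end{equation*}
whenever $\mu\in\cG_\Lambda$ and $u\in\mfh^{\otimes m}$ is supported in $\{x\,|\,\dist(x,\Lambda^c)\geq5\}$. The same bound holds for $\mu\in\cG$ and all compactly supported $u$. One can take $C_{1,p}=C\sqrt p$.
\end{prop}
\begin{proof}
It suffices to show for $\mu\in\cG_\Lambda$ that $\|I_m(u_\by)\|_{L_p(\mu)}\leq C_{m,p}\|u_\by\|$. If $u_\by\neq0$, then $B(y_i,4)\subset\Lambda$ for all $i$. By approximation, Fatou's lemma and $\mu\ll\nu$, we may replace $u_\by$ with a finite sum $v$ of tensor products of functions in $\Cc(\bigcup_iB(y_i,1))$. We normalize $\|v\|=1$ and put
\begin{equation*}
 Y:=1+\sum_{k=0}^m\|D^kI_m(v)\|^2,
\end{equation*}
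where $D^kI_m(v)\in\mfh^{\otimes k}$. Then $\nu(Y)\leq C$. Since $D^{m+1}I_m(v)=0$, we also have $\|DY\|\leq2Y$. For $\epsilon>0$ the function $F=p\log(Y/(1+\epsilon Y))$ is cylindrical, with $\|DF\|\leq2p$ and $\nu(F)\leq p\log\nu(Y)$. Proposition~\ref{prop:apriori} and the limit $\epsilon\to0$ show that $\mu(Y^p)$ is bounded by a constant depending on $m$ and $p$. For $m=1$ we take instead $F=\epsilon^{-1}\tanh(\epsilon t\phi(v))$. This gives $\mu(\re^{t\phi(v)})\leq\re^{C(1+t^2)}$ for all real $t$, and hence $C_{1,p}\leq C\sqrt p$.
\end{proof}

\section{Tightness}\label{sec:tightness}

The next proposition is stated for measures that satisfy the DLR equations only asymptotically. We need this generality in Sec.~\ref{sec:reflection}.

\begin{prop}\label{prop:tightness}
Let $P_k\to P$ be admissible polynomials of degree $n$ with kernels $\gamma^k_\Lambda$, and let $\sigma_k\ll\nu$ be probability measures. Suppose that for every disc $\Lambda$ and every bounded open $O\supset\bar\Lambda$
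\begin{equation}\label{eq:almost_dlr}
 \lim_{k\to\infty}\ \sup_F\,|\sigma_k(F-\gamma^k_\Lambda F)|=0,
\end{equation}
where $F$ ranges over $\cF(O)$-measurable functions with $|F|\leq1$. Then a subsequence of $(\sigma_k)$ converges on all bounded local functions to an element of $\cG(P)$.
\end{prop}
\begin{proof}
Let $r\in\bN_+$ and $\Lambda=B_{r+8}$. On $\cF(B_r)$ the total variation distance between $\sigma_k$ and $\sigma_k\gamma^k_\Lambda\in\cG_\Lambda(P_k)$ tends to zero. By Lemma~\ref{lem:local_entropy} below, the densities of $\sigma_k$ on $\cF(B_r)$ are therefore uniformly integrable with respect to $\nu$. Along a diagonal subsequence they converge weakly in $L_1(\nu)$ for every $r$. By Proposition~\ref{prop:moments}, $|\lim_k\sigma_k(\re^{\ri\phi(f)})-1|\leq C\|f\|_\Sigma$ for $f\in\Cc(\bR^2)$. By Minlos' theorem the limits are thus the restrictions of a single locally absolutely continuous measure $\mu$.

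Let now $\Lambda$ be any disc and $F$ be bounded and local. By Lemma~\ref{lem:free}~(B), $\gamma^k_\Lambda F\to\gamma_\Lambda F$ in $\nu$-probability. Together with uniform integrability and~\eqref{eq:almost_dlr} this gives $\mu(F)=\mu(\gamma_\Lambda F)$.
\end{proof}

\begin{lem}\label{lem:local_entropy}
For every $r>0$ there is $C$ such that the entropy of any $\mu\in\cG_{B_{r+8}}$ relative to $\nu$ on $\cF(B_r)$ is at most $C$.
\end{lem}
\begin{proof}
Write $\mu=\psi\re^{-V(B_{r+8})}\nu$. For $h\in\Cc(B_{r+2})$ and cylindrical $F$ we have
\begin{equation}\label{eq:ibp}
 \mu(\langle DF,h\rangle)=\mu\Big(F\,\big(\phi((1-\Delta)h)+\langle\wick{\nabla P(\phi)},h\rangle\big)\Big).
\end{equation}
Indeed, $\psi$ is invariant under shifts of $\phi$ by multiples of $h$. For bounded $\psi$ the identity is thus Gaussian integration by parts. It extends to all $\psi$ by truncation, the integrands being $\mu$-integrable by Proposition~\ref{prop:moments}.

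Let $\xi\in\Cc(B_{r+2})$ equal $1$ on $B_{r+1}$, and let $f_1,\dots,f_k\in\Cc(B_r)$ be orthonormal in $\mfh$. Put $h_i:=\xi Gf_i$. Then $\langle f_j,h_i\rangle=\delta_{ij}$ and $(1-\Delta)h_i=f_i-[\Delta,\xi]Gf_i$. Let $\varrho$ be the density of the law of $(\phi(f_1),\dots,\phi(f_k))$ under $\mu$ with respect to the standard Gaussian measure. By~\eqref{eq:ibp}, in the sense of distributions,
\begin{equation*}
 \partial_i\varrho=-\varrho\,\mu\big(S_i\,\big|\,\phi(f_1),\dots,\phi(f_k)\big),\qquad
 S_i:=\langle\xi\,\wick{\nabla P(\phi)},Gf_i\rangle-\phi([\Delta,\xi]Gf_i).
\end{equation*}
By the Gaussian logarithmic Sobolev inequality~\cite{Gross75}, the entropy of $\varrho$ is at most $\frac12\mu(\sum_iS_i^2)$.

We claim that $\sum_i\nu(S_i^2)\leq C$, independently of $k$. For the first term of $S_i$ this follows from Bessel's inequality and $\nu(\|\xi\,\wick{\nabla P(\phi)}\|^2)<\infty$. For the second term note that $[\Delta,\xi]G$, restricted to functions supported in $B_r$, has a smooth kernel and is therefore a Hilbert-Schmidt operator. By hypercontractivity, $\sum_iS_i^2$ is bounded in $L_2(\nu)$. It is a Wick polynomial of degree at most $2n-2$ with kernels supported in $\bar B_{r+2}$. Proposition~\ref{prop:moments} now gives $\mu(\sum_iS_i^2)\leq C$. Finally we let $k\to\infty$ along an orthonormal basis of the closure of $\Cc(B_r)$.
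\end{proof}

\section{Translational invariance}\label{sec:translation}

We construct a flow that translates the field in the disc $B_{R/2}$, leaves it unchanged outside $B_R$ and preserves $\nu$. The derivative $W_R$ of the interaction along this flow is a sum of about $R^2$ terms of size $1/R$. Nothing is known about their correlations. However, an integration by parts equates $\mu(W_R^2)$ with the expected second derivative of the interaction, which is a sum of about $R^2$ terms of size $1/R^2$.

\begin{prop}\label{prop:translation}
Every $\mu\in\cG$ is invariant under translations.
\end{prop}

As $\cG$ is mapped to itself by rotations, it suffices to consider translations along the first axis. The proof is given after three lemmas.

\begin{dfn}
Fix a function in $\Cc(B_1)$ that equals $1$ on $B_{1/2}$. For $R\geq1$ let $\zeta\in\Cc(B_R)$ be its dilation by $R$, and let $a:=\zeta^2$. For $f\in\Cc(\bR^2)$ we put
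\begin{equation*}
 \sL f:=(1-\Delta)\big(\zeta\,G\partial_1(\zeta f)\big),\qquad
 \sA f:=\partial_1(af),\qquad
 \sK f:=(\partial_1\zeta)\zeta f+[\Delta,\zeta]\,\partial_1G(\zeta f).
\end{equation*}
\end{dfn}

\begin{lem}\label{lem:flow}
We have $\sL=\sA-\sK$. The operators $\sK$ and $[\sA,\sK]$ are bounded on $\mfh$, their ranges are supported in $B_R$, and
\begin{equation}\label{eq:K_bounds}
 |\sK|_\Sigma\leq C/R,\qquad|[\sA,\sK]|_\Sigma\leq C/R^2.
\end{equation}
The closure of $\sL$ generates an orthogonal group $\re^{t\sL}$ on $\mfh$ that fixes every element supported in $B_R^c$.
\end{lem}
\begin{proof}
The first identity is the Leibniz rule. Since $[\Delta,\zeta]=2\nabla\zeta\cdot\nabla+(\Delta\zeta)$, the operator $\sK$ is a finite sum of operators $b\,\sM\,\zeta$. Here $b$ is a multiple of a derivative of $\zeta$ of order one or two, and $\sM$ is $1$ or $\partial^\alpha G$ with $|\alpha|\leq2$. As $\|b\|_{C^1}\leq C/R$, Lemma~\ref{lem:norms} gives the first bound in~\eqref{eq:K_bounds}.

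The commutators $[\sA,b]$ and $[\sA,\zeta]$ are multiplications by $a\,\partial_1b$ and $a\,\partial_1\zeta$. Their $C^1$ norms are at most $C/R^2$ and $C/R$. From $[a,G]=-G[\Delta,a]G$ we get
\begin{equation*}
 [\sA,\partial^\alpha G]=\partial_1[a,\partial^\alpha]G-(\partial^\alpha G)\big(\partial_1[\Delta,a]G\big).
\end{equation*}
Both $\partial_1[a,\partial^\alpha]$ and $\partial_1[\Delta,a]$ are differential operators of order at most two whose coefficients are derivatives of $a$ of positive order. Hence $|[\sA,\sM]|_\Sigma\leq C/R$, and the second bound in~\eqref{eq:K_bounds} follows from the Leibniz rule for commutators.

The closure of $\sA$ generates the strongly continuous group $\re^{t\sA}$ of push-forwards of distributions along the flow of the vector field $(-a,0)$, and $\Cc(\bR^2)$ is a core for it. Its bounded perturbation $\sL$ also generates a group. For test functions, $\langle f',G\sL f\rangle=\langle\zeta f',G\partial_1(\zeta f)\rangle$ is antisymmetric in $f,f'$, so this group is orthogonal. If $f\in\mfh$ is supported in $B_R^c$, then $\re^{t\sA}f=f$ and $\sK f=0$, whence $\re^{t\sL}f=f$.
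\end{proof}

By second quantization, $\re^{t\sL}$ defines a group $\alpha_t$ of $\nu$-preserving automorphisms of the algebra of random variables, with $\alpha_tI_m(u)=I_m((\re^{t\sL})^{\otimes m}u)$. It fixes all $\cF_{B_R^c}$-measurable functions. We write $\delta F:=\partial_t\alpha_tF|_{t=0}$ if this derivative exists in $L_p(\nu)$ for all $p<\infty$. Fix $g\in\Cc(B_{R+2})$ with $0\leq g\leq1$ and $g=1$ on $B_{R+1}$.

\begin{lem}\label{lem:W}
The derivatives $W_R:=\delta V(g)$ and $\delta W_R$ exist and are local Wick polynomials. For all $\mu\in\cG$ and $R\geq1$ we have $\mu(|\delta W_R|)\leq C$. Moreover, for every $r>0$ the distance in $L_2(\mu)$ from $W_R$ to the space of $\cF(\bR^2\setminus\bar B_r)$-measurable functions tends to zero as $R\to\infty$.
\end{lem}
\begin{proof}
The generator of $(\re^{t\sL})^{\otimes m}$ is $\sA^{(m)}-\sK^{(m)}$, on the domain of the generator $\sA^{(m)}$ of $(\re^{t\sA})^{\otimes m}$. Since $[\sA,\sK]$ is bounded, $\sK^{(m)}$ preserves this domain and $[\sA^{(m)},\sK^{(m)}]=[\sA,\sK]^{(m)}$. A push-forward maps $\delta_x^{\otimes m}$ to a tensor of the same form. Hence for $h\in\Cc(\bR^2)$ we have $(\re^{t\sA})^{\otimes m}k_m(h)=k_m(\re^{t\sA}h)$, and so $\sA^{(m)}k_m(h)=k_m(\sA h)$. Note also that $\sA g=\partial_1a$. By hypercontractivity it follows that $W_R=\sum_mI_m(u_m)$ and $\delta W_R=\sum_mI_m(v_m)$, where
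\begin{align*}
 u_m&=k_m(\partial_1a)-\sK^{(m)}k_m(g),\\
 v_m&=k_m(\partial_1(a\,\partial_1a))-2\sK^{(m)}k_m(\partial_1a)-[\sA,\sK]^{(m)}k_m(g)+(\sK^{(m)})^2k_m(g).
\end{align*}
These kernels are supported in $\bar B_{R+2}$. By Lemma~\ref{lem:norms}~(B),
\begin{equation*}
 \|k_m(g)\|_\Sigma\leq CR^2,\qquad\|k_m(\partial_1a)\|_\Sigma\leq CR,\qquad\|k_m(\partial_1(a\,\partial_1a))\|_\Sigma\leq C.
\end{equation*}
Together with~\eqref{eq:K_bounds} and Lemma~\ref{lem:norms}~(A) this bounds each of the four terms of $v_m$ by a constant in the norm $\|\cdot\|_\Sigma$. Proposition~\ref{prop:moments} gives $\mu(|\delta W_R|)\leq C$.

For the last claim consider the sum of $\|(u_m)_\by\|$ over those $\by$ that have a component in $\bar B_{r+1}$. The norms $\|k_m(g)_\by\|$ are bounded by $C$ and vanish unless the components of $\by$ lie within distance $2$ of each other. By~\eqref{eq:blocks}, the contribution of $\sK^{(m)}k_m(g)$ to the sum is therefore at most $C_r|\sK|_\Sigma\leq C_r/R$. The contribution of $k_m(\partial_1a)$ vanishes for large $R$. The remaining $(u_m)_\by$ are supported in $\bR^2\setminus\bar B_r$. We conclude by Proposition~\ref{prop:moments}.
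\end{proof}

\begin{lem}\label{lem:ward}
Let $\mu\in\cG$, and let $F$ be $1$, $W_R$ or $\re^{\ri\phi(f)}$ with $f\in\Cc(B_R)$. For every bounded local $\cF(\bR^2\setminus\bar B_R)$-measurable function $U$ we have
\begin{equation*}
 \mu(U\,\delta F)=\mu(U\,F\,W_R).
\end{equation*}
\end{lem}
\begin{proof}
All the functions involved are $\cF(O)$-measurable for some bounded $O$. By Definition~\ref{dfn:gibbs} with $\Lambda=B_{R+2}$, on $\cF(O)$ the measure $\mu$ agrees with $\psi\re^{-V(g)}\nu$ for some $\cF_{B_R^c}$-measurable $\psi$. For $k\in\bN_+$ the function $(\psi\wedge k)U$ is fixed by $\alpha_t$. Thus
\begin{equation*}
 t\mapsto\nu\big((\psi\wedge k)\,U\,(\alpha_tF)\,\re^{-\alpha_tV(g)}\big)
\end{equation*}
is constant. The functions $\re^{-\alpha_tV(g)}$ have the same law for all $t$ and lie in every $L_p(\nu)$, $p<\infty$. Using $|\re^{-x}-\re^{-y}|\leq|x-y|(\re^{-x}+\re^{-y})$ we may differentiate at $t=0$. This gives $\nu((\psi\wedge k)\,U\,(\delta F-FW_R)\,\re^{-V(g)})=0$. By Proposition~\ref{prop:moments}, $\delta F$ and $FW_R$ are $\mu$-integrable, so we can let $k\to\infty$.
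\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:translation}]
Lemma~\ref{lem:ward} with $U=1$, $F=W_R$ and Lemma~\ref{lem:W} give
\begin{equation*}
 \mu(W_R^2)=\mu(\delta W_R)\leq C.
\end{equation*}
Hence $W_R$ converges weakly in $L_2(\mu)$ to some $W_\infty$ along a sequence $R\to\infty$. Let $\mathcal H_r\subset L_2(\mu)$ be the closed subspace of $\cF(\bR^2\setminus\bar B_r)$-measurable functions. By Lemma~\ref{lem:W}, $W_\infty\in\mathcal H_r$ for every $r$. By Lemma~\ref{lem:ward} with $F=1$, $W_R$ is orthogonal to $\mathcal H_R$. So $\mu(W_RW_\infty)=0$ for every $R$, and $W_\infty=0$.

Let $f\in\Cc(\bR^2)$ and $F=\re^{\ri\phi(f)}$. For large $R$ we have $\delta F=\ri\,\phi(\partial_1f-\sK f)\,F$, and $\|\sK f\|_\Sigma\leq C\|f\|_\Sigma/R$. By Proposition~\ref{prop:moments} and Lemma~\ref{lem:ward}, along the above sequence,
\begin{equation*}
 \mu\big(\ri\,\phi(\partial_1f)\,\re^{\ri\phi(f)}\big)=\lim\mu(\delta F)=\lim\mu(FW_R)=0.
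\end{equation*}
Applied to $f_t(x):=f(x_1+t,x_2)$, this says that $t\mapsto\mu(\re^{\ri\phi(f_t)})$ has zero derivative.
\end{proof}

\section{Relative entropy}\label{sec:entropy}

In this section we transplant the interior of one finite volume measure into another. The boundary weights cancel exactly in the resulting entropy.

\begin{prop}\label{prop:swap}
There is $C$ such that for all $R\geq1$ and $\mu_1,\mu_2\in\cG_{B_{R+6}}$ there is a probability measure $\rho$ with $\Ent(\rho|\mu_2)\leq CR$ and
\begin{equation}\label{eq:close}
 |\rho(\re^{\ri\phi(f)})-\mu_1(\re^{\ri\phi(f)})|\leq C\re^{-R/16}\|f\|_\Sigma,\qquad f\in\Cc(B_{3R/4}).
\end{equation}
\end{prop}
\begin{proof}
Let $\Lambda=B_R$, $e=e_\Lambda$ and $V=V(\Lambda)$, and write $\mu_j=\psi_j\re^{-V}\nu$ with $\cF_{\Lambda^c}$-measurable $\psi_j$. For a pair of fields $(\phi,\phi')$ we exchange the exterior parts:
\begin{equation*}
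 \tilde\phi(f):=\phi((1-e)f)+\phi'(ef),\qquad\tilde\phi'(f):=\phi'((1-e)f)+\phi(ef).
\end{equation*}
This map is induced by an orthogonal involution of $\mfh\oplus\mfh$, so it preserves $\nu\otimes\nu$. Furthermore, $\psi_1(\tilde\phi')=\psi_1(\phi)$ and $\psi_2(\tilde\phi)=\psi_2(\phi')$. Hence the law of $(\tilde\phi,\tilde\phi')$ under $\mu_1\otimes\mu_2$ has density $\re^{Y}$ with respect to $\mu_2\otimes\mu_1$, where
\begin{equation*}
 Y:=V[\tilde\phi]-V[\phi]+V[\tilde\phi']-V[\phi']
\end{equation*}
and the brackets indicate the field on which $V$ is evaluated. Let $\rho$ be the law of $\tilde\phi$. Passing to a marginal does not increase relative entropy, so $\Ent(\rho|\mu_2)\leq(\mu_1\otimes\mu_2)(Y)$.

The measure $\mu_1\otimes\mu_2$ belongs to $\cG_{B_{R+6}}$ for the admissible polynomial $P(\tau)+P(\tau')$ on $\bR^{2d}$. So Proposition~\ref{prop:moments} applies to it. Define isometries $\iota,\jmath:\mfh\to\mfh\oplus\mfh$ by $\iota f=(f,0)$ and $\jmath f=((1-e)f,ef)$. The kernels of $V[\tilde\phi]-V[\phi]$ are
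\begin{equation*}
 (\jmath^{\otimes m}-\iota^{\otimes m})k_m(1_\Lambda)=\sum_{i=1}^m\big(\jmath^{\otimes(i-1)}\otimes(\jmath-\iota)\otimes\iota^{\otimes(m-i)}\big)k_m(1_\Lambda),
\end{equation*}
and they are supported in $\bar\Lambda$. Since $(\jmath-\iota)f=(-ef,ef)$, Lemma~\ref{lem:norms} bounds their norms $\|\cdot\|_\Sigma$ by
\begin{equation*}
 C\sum_{y\in\bZ^2\cap B_{R+1}}\re^{-\dist(y,\partial\Lambda)/4}\leq CR.
\end{equation*}
The other difference in $Y$ is treated in the same way, so $(\mu_1\otimes\mu_2)(|Y|)\leq CR$. Finally, $\tilde\phi(f)-\phi(f)=\phi'(ef)-\phi(ef)$. For $f\in\Cc(B_{3R/4})$, Lemma~\ref{lem:norms}~(C) gives $\|ef\|_\Sigma\leq C\re^{-R/16}\|f\|_\Sigma$, and~\eqref{eq:close} follows from Proposition~\ref{prop:moments}.
\end{proof}

\section{Reflection positivity}\label{sec:reflection}

Let $\Theta$ be the reflection in the line $x_1=0$. Given $\mu\in\cG$, we cut out a vertical strip and fill the plane with its mirror images. The result is symmetric and reflection positive by construction. We show that its entropy is of the order of the perimeter, which forces it to be a Gibbs measure. This measure is periodic by construction, and Proposition~\ref{prop:translation} makes it translationally invariant.

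\begin{prop}\label{prop:reflection}
Every $\mu\in\cG$ is invariant under $\Theta$ and reflection positive with respect to the line $x_1=0$.
\end{prop}
\begin{proof}
Let $s>0$ and let $\sigma\in\cG$ be given by Lemma~\ref{lem:mirror} below. By Proposition~\ref{prop:translation} both $\mu$ and $\sigma$ are translationally invariant. As they agree on $\cF((0,s)\times\bR)$, they agree on $\cF((-s/2,s/2)\times\bR)$. For a bounded local $F$ and large $s$, the functions $F$ and $\Theta F$ are measurable with respect to the latter $\sigma$-algebra. So both properties pass from $\sigma$ to $\mu$.
\end{proof}

\begin{lem}\label{lem:mirror}
For every $\mu\in\cG$ and $s>0$ there is $\sigma\in\cG$ that agrees with $\mu$ on $\cF((0,s)\times\bR)$, is invariant under $\Theta$, and is reflection positive with respect to the line $x_1=0$.
\end{lem}
\begin{proof}
In this proof constants may depend on $s$, and $R$ is large. For $j\in\bZ$ let $\Gamma_j:=\{js\}\times\bR$ and $S_j:=[js,(j+1)s]\times\bR$, and let $\Theta_j$ be the reflection in $\Gamma_j$.

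\emph{Step 1: reference measure.} Let $I:=[-R-6,R+6]$ and $J:=\lceil(R+6)/s\rceil$. Let $\Omega$ and $\lambda$ be the ground state and the eigenvalue from Lemma~\ref{lem:transfer}, and let $\Omega_j$ be the translate of $\Omega$ to $\Gamma_j$. We put
\begin{equation*}
 \pi:=\lambda^{-2J}\,\Omega_{-J}\,\Omega_J\,\re^{-V([-Js,Js]\times I)}\,\nu.
\end{equation*}
By the Markov property of $\nu$ and the eigenvalue equation, $\pi$ is a probability measure. Its restriction to $\cF_{S_j}$, $-J\leq j<J$, has density $\lambda^{-1}\Omega_j\Omega_{j+1}\re^{-V([js,(j+1)s]\times I)}$ with respect to $\nu$. These restrictions are thus mapped to each other by the translations by multiples of $(s,0)$ and by the reflections $\Theta_i$. Under $\pi$ the fields on the two sides of $\Gamma_j$ are conditionally independent given $\cF_{\Gamma_j}$, because the density of $\pi$ factorizes. Also, $\pi$ is invariant under $\Theta$ and belongs to $\cG_{B_{R+6}}$.

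\emph{Step 2: choice of a strip.} Let $\mu_1\in\cG_{B_{R+6}}$ agree with $\mu$ on $\cF(B_R)$, and let $\rho$ be given by Proposition~\ref{prop:swap} with $\mu_2=\pi$. Denote by $H_j$ and $h_j$ the entropies of $\rho$ relative to $\pi$ on $\cF_{S_j}$ and on $\cF_{\Gamma_j}$. We claim that
\begin{equation}\label{eq:superadditive}
 \sum_{j=-J}^{J-1}(H_j-h_j)\leq\Ent(\rho|\pi),\qquad\sum_{j=-J}^{J-1}(H_j-h_{j+1})\leq\Ent(\rho|\pi).
\end{equation}
Let $\varrho_j$, $\tilde q_j$ and $\tilde p_j$ be the densities of $\rho$ with respect to $\pi$ on $\cF_{[-Js,js]\times\bR}$, $\cF_{S_j}$ and $\cF_{\Gamma_j}$. By conditional independence, $\varrho_j\tilde q_j/\tilde p_j$ is a probability density with respect to $\pi$. Jensen's inequality gives
\begin{equation*}
 \rho(\log\varrho_{j+1})\geq\rho\big(\log(\varrho_j\tilde q_j/\tilde p_j)\big)=\rho(\log\varrho_j)+H_j-h_j.
\end{equation*}
Summing over $j$ proves the first inequality in~\eqref{eq:superadditive}, and the second is symmetric. All summands in~\eqref{eq:superadditive} are non-negative and $\Ent(\rho|\pi)\leq CR$. Hence there is $j$ with $|js|\leq R/4$ such that
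\begin{equation}\label{eq:good_strip}
 2H_j-h_j-h_{j+1}\leq C.
\end{equation}

\emph{Step 3: repeated reflection.} Let $q_0$ be the translate of $\tilde q_j$ from $S_j$ to $S_0$, and define $q_i$ for $-J\leq i<J$ by $q_i=\Theta_iq_{i-1}$. Elements of $\mfh$ supported in $\Gamma_i$ are of the form $\delta_{is}\otimes f$, so $\Theta_i$ fixes all $\cF_{\Gamma_i}$-measurable functions. Therefore
\begin{equation*}
 p_i:=\pi(q_i|\cF_{\Gamma_i})=\pi(q_{i-1}|\cF_{\Gamma_i}),\qquad|i|<J.
\end{equation*}
With the convention $0/0=0$ we define
\begin{equation*}
 \sigma_R:=\frac{\prod_{i=-J}^{J-1}q_i}{\prod_{i=-J+1}^{J-1}p_i}\ \pi.
\end{equation*}
Integrating out the strips one at a time from either end, we see that $\sigma_R$ is a probability measure. We also see that its density with respect to $\pi$ on $S_k\cup\dots\cup S_l$ is $q_k\cdots q_l/(p_{k+1}\cdots p_l)$. In particular, expectations of functions of the field in $[-Js,Js]\times\bR$ do not change under translations by multiples of $(2s,0)$ that keep them in this region.

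The density of $\sigma_R$ has the form $\varrho_+\,(\Theta\varrho_+)/p_0$, where $\varrho_+$ depends on the field in the right half-plane. Hence $\sigma_R$ is invariant under $\Theta$. For bounded $F$ depending on the field in that half-plane,
\begin{equation*}
 \sigma_R(\overline{\Theta F}\,F)=\pi\big(|\pi(F\varrho_+|\cF_{\Gamma_0})|^2/p_0\big)\geq0.
\end{equation*}
Each $q_i$ has entropy $H_j$, and the entropies of the $p_i$ alternate between $h_j$ and $h_{j+1}$. By~\eqref{eq:good_strip},
\begin{equation}\label{eq:small_entropy}
 \Ent(\sigma_R|\pi)\leq J\,(2H_j-h_j-h_{j+1})+\max(h_j,h_{j+1})\leq CR.
\end{equation}
Let $\bar\sigma_R$ be the average of the translates of $\sigma_R$ by $(0,k)$ with $k\in\bZ$, $|k|\leq R/4$. It is again $\Theta$-invariant and reflection positive. Since $\mu$ is translationally invariant, \eqref{eq:close} implies
\begin{equation}\label{eq:strip_limit}
 \lim_{R\to\infty}\bar\sigma_R(\re^{\ri\phi(f)})=\mu(\re^{\ri\phi(f)}),\qquad f\in\Cc((0,s)\times\bR).
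\end{equation}

\emph{Step 4: DLR equations.} Fix a disc $\Lambda$ and a bounded open set $O\supset\bar\Lambda$. Constants may now depend on $O$. Let $F$ be real and $\cF(O)$-measurable with $|F|\leq1$, and let $M_z$ be the translate of $M:=F-\gamma_\Lambda F$ by $z$. Put $\mathcal Z:=(2s\bZ\times\bZ)\cap[-R/4,R/4]^2$. By the periodicity of $\sigma_R$,
\begin{equation*}
 \bar\sigma_R(M)=\frac1{|\mathcal Z|}\sum_{z\in\mathcal Z}\sigma_R(M_z).
\end{equation*}
We split $\mathcal Z$ into at most $C$ classes so that within each class $\mathcal Z'$ the sets $O+z$ are disjoint. For distinct $z,z'\in\mathcal Z'$ the function $M_{z'}$ is $\cF_{(\Lambda+z)^c}$-measurable by Lemma~\ref{lem:dlr}~(A). Moreover, $\pi(M_z|\cF_{(\Lambda+z)^c})=0$ because $\pi\in\cG_{\Lambda+z}$. So under $\pi$ the variables $M_z$, $z\in\mathcal Z'$, taken in any order, are martingale differences bounded by $2$. The entropy inequality, the Azuma-Hoeffding bound and~\eqref{eq:small_entropy} give, for real $t$,
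\begin{equation*}
 t\sum_{z\in\mathcal Z'}\sigma_R(M_z)\leq\Ent(\sigma_R|\pi)+\log\pi\Big(\exp\Big(t\sum_{z\in\mathcal Z'}M_z\Big)\Big)\leq CR+2t^2|\mathcal Z|.
\end{equation*}
Since $|\mathcal Z|$ is of order $R^2$, the choice $t=\pm R^{-1/2}$ yields $|\bar\sigma_R(M)|\leq CR^{-1/2}$, uniformly in $F$.

By Proposition~\ref{prop:tightness}, along a sequence $R\to\infty$ the measures $\bar\sigma_R$ converge on bounded local functions to some $\sigma\in\cG$. The limit is $\Theta$-invariant and reflection positive, and by~\eqref{eq:strip_limit} it agrees with $\mu$ on $\cF((0,s)\times\bR)$.
\end{proof}

\section{Clustering}\label{sec:cluster}

Once translational invariance is known, the rest follows the standard pattern for lattice systems~\cite{Georgii}.

\begin{prop}\label{prop:cluster}
A measure $\mu\in\cG$ is extremal if and only if it has the cluster property. Every $\mu\in\cG$ is the barycenter of a probability measure on the extreme points of $\cG$.
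\end{prop}
\begin{proof}
Let $\Lambda$ be a disc and $F$ be bounded and local. By Lemma~\ref{lem:dlr}, $\mu(UF)=\mu(U\gamma_\Lambda F)$ for all bounded local $\cF(\bR^2\setminus\bar\Lambda)$-measurable $U$. By a monotone class argument the word local can be omitted. Hence conditioning $\mu$ on an event of positive probability in $\bigcap_r\cF(\bR^2\setminus\bar B_r)$ gives a Gibbs measure. If $\mu$ is extremal, this $\sigma$-algebra is therefore trivial. By the backward martingale theorem, $\mu(F|\cF(\bR^2\setminus\bar B_r))\to\mu(F)$ in $L_2(\mu)$ for all $F\in L_2(\mu)$. Together with translational invariance this gives the cluster property for local $F'$, and by density for all $F'$.

Conversely, let $\mu=(\mu_1+\mu_2)/2$ have the cluster property, with $\mu_1,\mu_2\in\cG$. By Proposition~\ref{prop:translation} the bounded density $\varrho=\rd\mu_1/\rd\mu$ is translationally invariant. So $\mu(\varrho^2)=\mu(\varrho)^2$ and $\varrho=1$.

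Finally, let $(f_k)$ be a sequence in $\Cc(\bR^2)$ that is dense in $\sS(\bR^2)$. By Propositions~\ref{prop:moments} and~\ref{prop:tightness}, the affine map $\mu\mapsto(\mu(\re^{\ri\phi(f_k)}))_k$ is a bijection from $\cG$ onto a compact convex subset of $\mathbb C^{\bN}$. The last claim follows from Choquet's theorem.
\end{proof}

\appendix

\section{Function spaces}\label{sec:spaces}

\begin{lem}\label{lem:norms}
The following bounds hold, with $C$ depending on $m$.
\begin{enumerate}
\item[(A)] $\|\sT_iu\|_\Sigma\leq C|\sT|_\Sigma\|u\|_\Sigma$ and $|\sT\sT'|_\Sigma\leq C|\sT|_\Sigma|\sT'|_\Sigma$.
\item[(B)] $|b|_\Sigma\leq C\|b\|_{C^1}$ for the multiplication by a function $b$, and $|\partial^\alpha G|_\Sigma<\infty$ for $|\alpha|\leq2$. Moreover, $\|k_m(g)_\by\|\leq C\sup_{B(y_1,1)}|g|$, and $k_m(g)_\by=0$ if $|y_i-y_j|>2$ for some $i,j$. For $m=1$ the norm $\|\cdot\|_\Sigma$ is bounded by a Schwartz semi-norm.
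\item[(C)] $|e_\Lambda|_\Sigma\leq C$ uniformly in the disc $\Lambda$. If $u\in\mfh^{\otimes m}$ is supported in $\bar\Lambda$, then
\begin{equation*}
 \|(e_\Lambda)_iu\|_\Sigma\leq C\sum_\by\re^{-\dist(y_i,\partial\Lambda)/4}\,\|u_\by\|.
\end{equation*}
\end{enumerate}
\end{lem}
\begin{proof}
We insert the identity $1=\sum\chi_w\chi_{w'}$, where the sum is over $w,w'\in\bZ^2$ with $|w-w'|\leq2$. This gives
\begin{equation}\label{eq:blocks}
 \|(\sT_1u)_\by\|\leq\sum_{|w-w'|\leq2}\|\chi_{y_1}\sT\chi_w\|\,\|u_{(w',y_2,\dots,y_m)}\|,
\end{equation}
and similarly for the other tensor factors and for products of operators. Item~(A) follows.

Multiplication by $b$ is bounded on $H^1$, and so on $\mfh$, with norm at most $C\|b\|_{C^1}$. The operator $\partial^\alpha G$ has a bounded symbol, and away from the diagonal its kernel is smooth and decays exponentially with all derivatives. Further, $k_m(g)_\by=k_m(g\chi_{y_1}\cdots\chi_{y_m})$ and $\|k_m(h)\|\leq C\|h\|_{L_2}$, because the $m$-th power of the kernel of $G$ is integrable. The last claim of (B) follows from $\|\chi_yf\|\leq C\sup_{B(y,1)}|f|$.

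For (C) let $v:=G_\Lambda(\chi_wf)\in H^1_0(\Lambda)$ and $\omega(x):=\re^{|x-w|/2}$. Testing the equation for $v$ with $\omega^2v$ we get
\begin{equation*}
 \|\omega v\|^2_{H^1}=\langle\omega\chi_wf,\omega v\rangle+\int|\nabla\omega|^2|v|^2\leq C\|f\|\,\|\omega v\|_{H^1}+\tfrac14\|\omega v\|^2_{H^1}.
\end{equation*}
Hence $\|v\|_{H^1(B(y,1))}\leq C\re^{-|y-w|/2}\|f\|$. Since $e_\Lambda\chi_wf=\chi_wf-(1-\Delta)v$, it follows that $\|\chi_ye_\Lambda\chi_w\|\leq C\re^{-|y-w|/2}$. If $f$ is supported in $\bar\Lambda$, then $e_\Lambda f$ is supported in $\partial\Lambda$. So for $u$ supported in $\bar\Lambda$ only those $\by$ with $\dist(y_i,\partial\Lambda)\leq1$ contribute to $\|(e_\Lambda)_iu\|_\Sigma$, and we conclude by~\eqref{eq:blocks}.
\end{proof}

We denote by $L^\alpha_p$ the Bessel potential space on $\bR^2$, with norm $\|(1-\Delta)^{\alpha/2}\cdot\|_{L_p}$. For $|\alpha|\leq1$ and $1<p<\infty$, multiplication by $\eta$ acts on it with norm at most $C\|\eta\|_{C^1}$. The next lemma is a local form of an estimate in Appendix~A of~\cite{DDJ}.

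\begin{lem}\label{lem:product}
There are $\kappa\in(0,1)$ and $p\in(1,\infty)$ depending only on $n$ with the following property. For every $\epsilon>0$ there is $C$ such that for all discs $B$ of radius in $[2,3]$, all $\varPsi\in C^\infty(\bar B,\bR^d)$, all $Z\in\Cc(B)$ and all $1\leq|\beta|\leq n-1$
\begin{equation*}
 |\langle Z,\varPsi^\beta\rangle|\leq\epsilon\Big(1+\int_B(|\nabla\varPsi|^2+|\varPsi|^n)\Big)+C\|Z\|^p_{L^{-\kappa}_p}.
\end{equation*}
\end{lem}
\begin{proof}
Let $A$ be the expression in the large brackets. By reflection in $\partial B$ we extend $\varPsi$ to a function supported in the concentric disc of radius $4$, with $\|\varPsi\|_{H^1}\leq CA^{1/2}$ and $\|\varPsi\|_{L_n}\leq CA^{1/n}$. Put $\theta:=1/n$, $1/r:=\theta/2+(1-\theta)/n$ and $1/q:=1/r+(n-2)/n$. Then $(n-1)/n<1/q<1$. For $|h|\leq1$, interpolation between $L_2$ and $L_n$ gives $\|\varPsi(\cdot+h)-\varPsi\|_{L_r}\leq C|h|^\theta A^{1/r}$. By H\"older's inequality,
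\begin{equation*}
 \|\varPsi^\beta\|_{L_q}\leq CA^{1/q},\qquad\|\varPsi^\beta(\cdot+h)-\varPsi^\beta\|_{L_q}\leq C|h|^\theta A^{1/q}.
\end{equation*}
Hence $\|\varPsi^\beta\|_{L^\kappa_q}\leq CA^{1/q}$ for $\kappa=\theta/2$. The claim follows by duality and Young's inequality, with $1/p=1-1/q$.
\end{proof}

\section{Stochastic estimates}\label{sec:stochastic}

The results in this appendix are known. The references for Lemmas~\ref{lem:free} and~\ref{lem:torus} state them for $d=1$. Apart from Gaussian computations, which are done component by component, their proofs use only the lower bound $-C(1+c)^{n/2}$ for the polynomial $P$ Wick ordered with variance $c$. By Young's inequality this bound holds for every admissible $P$.

\begin{lem}[{\cite[Ch.~I, IV, V]{Simon}}]\label{lem:free}
The free field has the following properties.
\begin{enumerate}
\item[(A)] (Hypercontractivity.) On Wick polynomials of a given degree all norms of $L_p(\nu)$, $1\leq p<\infty$, are equivalent.
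\item[(B)] (Nelson's estimate.) For bounded $g\geq0$ of compact support and $p<\infty$, the norm of $\re^{-V(g)}$ in $L_p(\nu)$ is finite and locally bounded in $P$.
\item[(C)] (Markov property.) Under $\nu$, the $\sigma$-algebras of the two closed half-planes bounded by a line $\Gamma$ are conditionally independent given $\cF_\Gamma$.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Ch.~8]{GJ}, \cite{GRS76,DPD,MW}}]\label{lem:torus}
Let $X$ have the law $\nu_{\ell,N}$ from Sec.~\ref{sec:apriori}, let $Z$ be a Wick monomial in $X$, and let $\Lambda$ be a disc.
\begin{enumerate}
\item[(A)] For $p<\infty$, the variable $\exp(-\int_\Lambda\wick{P(X)})$ is bounded in $L_p$ uniformly in $N$ and in large $\ell$. For test functions $f_1,\dots,f_k$, the law of $(\int_\Lambda\wick{P(X)},X(f_1),\dots,X(f_k))$ converges, as $N\to\infty$ and then $\ell\to\infty$, to the law of $(V(\Lambda),\phi(f_1),\dots,\phi(f_k))$ under $\nu$.
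\item[(B)] For $\kappa>0$, $1<p<\infty$ and $\xi\in\Cc(\bR^2)$, the expectation $\bE\|\xi Z\|^p_{L_p^{-\kappa}}$ is bounded uniformly in $N$, in $\ell\geq1$ and in translations of $\xi$.
\item[(C)] For fixed $\ell$, the variables $1_\Lambda Z$ converge as $N\to\infty$ in the space of $H^{-1}(\bT)$-valued random variables with finite fourth moment. In particular, $\bE\|(1-\Pi)1_\Lambda Z\|^4_{H^{-1}(\bT)}\to0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:transfer}
Let $s>0$, let $I$ be a bounded interval and let $\Gamma_0=\{0\}\times\bR$. Define the operator $\sT$ on $L_2(\cF_{\Gamma_0},\nu)$ by
\begin{equation*}
 \langle F,\sT F'\rangle=\nu\big(F\,\re^{-V([0,s]\times I)}\,F'_{(s,0)}\big).
\end{equation*}
Then $\sT$ is bounded and self-adjoint, and $\lambda:=\|\sT\|>0$ is an eigenvalue with a normalized eigenvector $\Omega\geq0$.
\end{lem}
\begin{proof}
The operator is symmetric, by reflection in the line $x_1=s/2$, and it preserves positivity. Nelson's hypercontractive bound for the free Hamiltonian~\cite[Ch.~I]{Simon} gives
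\begin{equation*}
 \|FF'_{(s,0)}\|_{L_q}\leq\|F\|_{L_{q(1+\re^{-s})}}\|F'\|_{L_{q(1+\re^{-s})}},\qquad q\geq1.
\end{equation*}
We choose $q>1$ with $q(1+\re^{-s})<2$. By H\"older's inequality and Lemma~\ref{lem:free}~(B), $\sT$ is then bounded from $L_2$ to $L_p$ for some $p>2$. By a theorem of Gross~\cite{Gross72}, a self-adjoint positivity preserving operator on a probability space with this property has its norm as an eigenvalue. The absolute value of an eigenvector is again an eigenvector.
\end{proof}

\end{document}
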